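\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{setup}{Basic Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\U}{\mathrm U}
\newcommand{\eps}{\varepsilon}
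\newcommand{\ux}{\underline{x}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Weak and strong topological phases of interacting lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A translation-invariant invertible phase of an interacting lattice system is expected to be the sum of a strong phase and stacks of lower-dimensional phases. We prove this in every dimension, for spins and fermions, with any compact group of unitary or antiunitary on-site symmetries. The decomposition diagonalizes the passage to larger unit cells. It follows that the symmetry breaking colimit is the direct sum of the group of coarse phases and a rational vector space. The main step restores a broken translation symmetry by superposing randomly placed domains.
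\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
A three-dimensional band insulator with time-reversal symmetry carries one strong and three weak $\Z/2$-indices \cite{FKM}, and the weak ones are realized by stacking two-dimensional insulators. In any dimension and symmetry class, the K-theory of the Brillouin torus splits in the same way \cite{Kitaev}. Li and Thiang \cite{LT} recently gave this dichotomy an intrinsic meaning. They call a class weak if it becomes divisible in the colimit over all finite-index subgroups of the symmetry group. For $\Z^d$, they show that the quotient by the weak classes is the coarse index group, which describes phases without spatial symmetry. All of this concerns non-interacting particles.

In this paper, we establish the same picture for \emph{interacting} systems. Fix a group of on-site symmetries. Let $\IP_d$ be the group of invertible phases in dimension $d$ with no spatial symmetry, which we call \emph{coarse} phases. Let $\IP_d^\Gamma$ be the corresponding group when states, ancillas and deformations are all invariant under $\Gamma\subseteq\Z^d$. We use the operator-algebraic notion of phase of Kapustin, Sopenko and Yang \cite{KSY}, in which deformations are generated by almost local Hamiltonians. Our main result, Theorem~\ref{thm:main}, is an isomorphism
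\begin{equation}\label{eq:main}
\IP_d^{\Z^d}\simeq\bigoplus_{k=0}^d\big(\IP_k\big)^{\oplus\binom dk}.
\end{equation}
Forgetting the translations is the projection onto $\IP_d$. Enlarging the unit cell by a factor $N$ in every direction multiplies the summands $\IP_k$ by $N^{d-k}$. The symmetry breaking colimit is therefore
\[
\colim_{[\Z^d:\Gamma]<\infty}\IP_d^\Gamma\simeq\IP_d\oplus\bigoplus_{k<d}\big(\IP_k\otimes\Q\big)^{\oplus\binom dk}.
\]
The proof needs no knowledge of the groups $\IP_k$, and we do not compute them.

Formula \eqref{eq:main} has long been expected. It is predicted by group cohomology models \cite{CGLW,CZBVB}, and it is the translation case of the crystalline equivalence principle \cite{TE}. Xiong \cite{Xiong} derived it from a generalized cohomology hypothesis, and Freed and Hopkins \cite[Example 2.3]{FH} from a field-theoretic ansatz. It underlies the computation of interacting weak phases in \cite{ADK}. On the lattice, the one-dimensional case was obtained for matrix product states in \cite{CGW}. In two dimensions, Jappens \cite{Jappens} constructed weak indices and stated the corresponding split exact sequences as conjectures. The closest result is due to Kubota \cite{Kubota}, who constructed a spectrum of invertible gapped Hamiltonians and proved that its crystallographic assembly map is split injective. For $\Z^d$, this exhibits the expected answer as a direct summand. These two papers use different classes of states and decay conditions from ours, so we prove every part of \eqref{eq:main} directly. The essential new assertion is \emph{completeness}: there are no further translation-invariant phases.

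The difficulty is that completeness requires building an invariant deformation out of non-invariant ones. Cutting a state into slabs works only when the cuts are far apart, and this enlarges the unit cell. There might thus be phases that vanish on every large supercell, like the Nil terms of algebraic K-theory \cite{Farrell}.

We exclude them by breaking the symmetry at random. Independent bits at the lattice sites select a pattern of large domains by a translation-covariant rule. Each domain uses its own translate of a given disentangling evolution, and we interpolate between neighbouring domains. We then replace the bits by qubits in a product state, so that all patterns occur in superposition and the evolution is exactly invariant. This leaves Berry phases on the qubits. We show that they lift to a real-valued cocycle, and can therefore be removed by an invariant Hamiltonian. The outcome is Theorem~\ref{thm:restore}.

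Several tools are adapted from earlier work. The pump and swindle arguments go back to Kitaev, and we use them with the virtual dimensions of \cite{Kubota}. The filters and the iteration in Section~\ref{sec:rigid} are modelled on the stability theory of \cite{BHM,MZ}. Lemma~\ref{lem:cube} is a many-body version of Yu's device for making homotopies uniformly Lipschitz \cite{Yu}. The domains resemble the covers of dynamic asymptotic dimension \cite{GWY}, and are chosen by an algorithm in the style of Luby \cite{Luby}.

\section{Invertible states and their phases}\label{sec:setup}

\begin{notation}
The lattice $\Z^D$, $D\geq1$, carries the maximum norm, and is regarded as a subset of $\Z^{D+1}$. A function on $[1,\infty)$ is \emph{rapid} if it is positive, non-increasing and $O(r^{-\infty})$, that is, $O(r^{-p})$ for every $p$. All such estimates are uniform in the lattice position.
\end{notation}

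\subsection{Systems and generators}

\begin{setup}
We fix a compact group $G$, a continuous homomorphism $G\to\{\pm1\}$ specifying the antiunitary elements, and a central unitary element $(-1)^F$ with square $1$. A \emph{site space} is a finite-dimensional Hilbert space with such an action of $G$ and a distinguished invariant unit vector, its \emph{vacuum}. It is graded by $(-1)^F$, and all tensor products are graded. Spin systems are the case $(-1)^F=1$.
\end{setup}

A representation without invariant vectors is accommodated by adding one. A \emph{system} is a set $\Lambda\subseteq\Z^D$ with a site space $\cH_x$ for each $x\in\Lambda$. Systems are tensored site by site, with missing sites counted as $\C$. We write $\cA_Z$ for the C*-algebra of observables in $Z\subseteq\Lambda$. The closed ball $B(x,r)$ and the closed neighbourhood $Z^{+r}$ are taken inside $\Lambda$.

All states are $G$-invariant, and $\|a\|_\psi=\psi(a^*a)^{1/2}$. The product of the vacua is denoted by $\Omega$ on every system, and \emph{ancillas} are always adjoined in this state. Let $\nu_x$ be the projection onto the orthogonal complement of the vacuum in $\cH_x$. If $\psi(\nu_x)=0$ for all $x\notin Z$, then $\psi=\psi|_Z\otimes\Omega$.

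\begin{definition}
Let $f$ be rapid. An \emph{$f$-generator} $K$ is a family of skew-adjoint $G$-invariant operators
\[
K_{x,r}(t)\in\cA_{B(x,r)},\qquad x\in\Lambda,\quad r=1,2,\dots,
\]
continuous in $t\in[0,1]$, such that $\|K_{x,r}\|\coloneqq\sup_t\|K_{x,r}(t)\|\leq f(r)$. We call $x$ the \emph{centre} and $r$ the \emph{radius} of a term, and $f$ the \emph{control}. We put
\[
\|K\|_\infty=\sup_{x,r}\|K_{x,r}\|,\qquad \|K\|_1=\sum_{x,r}\|K_{x,r}\|.
\]
\end{definition}

A finite sum of terms has a propagator $U_t$, given by $\dot U=KU$ and $U_0=1$. The limits $\tau^K_t(a)=\lim U_t^*aU_t$ over finite sums are automorphisms, and we write $K\psi=\psi\circ\tau_1^K$. The reversed generator $\bar K(t)=-K(1-t)$ generates the inverse of $\tau^K_1$. The \emph{word} $(K^1,\dots,K^n)$ is the generator that runs its letters in $n$ consecutive time intervals, starting with $K^1$. Time is reparametrized in a fixed smooth way so that each letter vanishes near the ends of its interval.

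\subsection{Locality estimates}
For $Z$ finite, let $K^{Z,R}$ consist of the terms of $K$ with centre in $Z^{+R}$ and radius at most $R$. We call $K$ \emph{$g$-local at scale $R$} if
\[
\big\|\tau_t^K(a)-\tau_t^{K^{Z,R}}(a)\big\|\leq|Z|\,\|a\|\,g(R)
\]
for all $t$, all finite $Z$ and all even $a\in\cA_Z$, and the same holds for $\bar K$. The next two lemmas are forms of the Lieb--Robinson bound; see Appendix~\ref{app:LR}.

\begin{lemma}\label{lem:LR}
\begin{enumerate}
\item An $f$-generator is $g$-local at all scales, for a rapid $g$ depending only on $f$ and $D$.
\item There is a universal rapid function $g_0$ with the following property. Suppose the terms of $K$ have radius at most $\rho$, and put
\[
\sigma=\sup_y\sum_{(x,r):\,y\in B(x,r)}|B(x,r)|\,\|K_{x,r}\|.
\]
If $\rho(1+\sigma)\leq R^{7/8}$, then $K$ is $g_0$-local at scale $R$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:relative}
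Let $K,K'$ be $f$-generators with $\|K-K'\|_1<\infty$. The $G$-invariant unitary $u=u(K,K')=\lim U_1^*U_1'$ exists, and
\[
\tau_1^{K'}=u^*\tau_1^K(\cdot)u,\qquad\|u-1\|\leq\|K-K'\|_1,\qquad u(K,K')u(K',K'')=u(K,K'').
\]
Suppose that, apart from terms of total norm $\delta$, the terms of $K-K'$ have $r\leq R$ and $B(x,r)\subseteq Z$. Then
\[
\|u(K,K')-u(K^{Z,R},K'^{Z,R})\|\leq2\delta+|Z|^2\,O(R^{-\infty}).
\]
\end{lemma}

None of these bounds depends on $\Lambda$ or on the dimensions of the site spaces.

\subsection{Phases}
A system is \emph{$d$-dimensional} if the projection of $\Lambda$ to the first $d$ coordinates has finite fibres. The remaining coordinates are called \emph{virtual}.

\begin{definition}
Let $\Gamma\subseteq\Z^d$ be a subgroup. A \emph{phase} is an equivalence class of states on $d$-dimensional systems. The relation is generated by on-site isomorphisms of systems, by $\psi\sim\psi\otimes\Omega$, and by $\psi\sim K\psi$. All systems, states, isomorphisms and generators here are $\Gamma$-invariant. Phases form a commutative monoid under $\otimes$, and $\IP_d^\Gamma$ is its group of invertible elements, written additively. We put $\IP_d=\IP_d^{\{0\}}$.
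\end{definition}

A \emph{disentangler} for $\psi$ is a generator $K$ with $K\psi=\Omega$. Thus $[\psi]=0$ in $\IP_d^\Gamma$ exactly when $\psi$ has a $\Gamma$-invariant disentangler after ancillas are adjoined. We call $\psi$ \emph{$f$-invertible} if there is a state $\check\psi$, on a system in the same $\Z^D$, such that an $f$-generator disentangles $\psi\otimes\check\psi$. When we work in $\IP_d^\Gamma$, these data are understood to be $d$-dimensional and $\Gamma$-invariant. A family of states is \emph{uniformly invertible} if one $f$ and one $D$ serve for all of them.

We will often exchange two copies of a site space. To do this continuously in the presence of antiunitary symmetries, adjoin an even ancilla $\C^2$, on which unitary elements of $G$ act trivially and antiunitary ones by complex conjugation. With $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, put
\begin{equation}\label{eq:swap}
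S=\tfrac\pi2(1-\mathrm{flip})\otimes J.
\end{equation}
This operator is skew-adjoint and $G$-invariant. It annihilates the vacuum, and $e^S=\mathrm{flip}$.

Finally, let $\varphi$ be a Lipschitz map of sites with uniformly bounded fibres. Placing $\cH_x$ at $\varphi(x)$ pushes forward states and generators, and the new control depends only on the old one and the bounds on $\varphi$. If $\varphi$ is $\Gamma$-equivariant and moves sites a bounded distance, it does not change the phase. Indeed, we can adjoin a copy of $\cH_x$ at $\varphi(x)$ and apply \eqref{eq:swap} to all these pairs at once.

\begin{remark}
For $\Gamma$ of finite index, the virtual coordinates are bounded, so they can be collapsed. We are then dealing with ordinary periodic systems on $\Z^d$. For other $\Gamma$, virtual coordinates allow an unbounded density of ancillas. They play the part of an ample module for the Roe algebra, as in \cite{Kubota}.
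\end{remark}

\section{Rigidity of invertible states}\label{sec:rigid}
Our later constructions disentangle states only approximately. This section shows how to remove the error.

\subsection{Filters}
\begin{definition}
A state $\psi$ has \emph{$(\kappa,f)$-filters at scale $r$} if for each $x$ there is a $G$-invariant $\Pi_x\in\cA_{B(x,\kappa r)}$, with $0\leq\Pi_x\leq1$, such that
\[
\|1-\Pi_x\|_\psi\leq f(r),\qquad\|a\Pi_x\|\leq\|a\|_\psi+f(r)\|a\|\quad\text{for even }a\in\cA_{B(x,r)}.
\]
\end{definition}

Translations act freely on sites, so the filters of a $\Gamma$-invariant state can be chosen covariantly. We always do so. All constructions in this section then take $\Gamma$-invariant data to $\Gamma$-invariant data.

\begin{lemma}\label{lem:filters}
\begin{enumerate}
\item Suppose $\psi$ has $(\kappa,f)$-filters at scale $3r$, and $K$ is $g$-local at scale $r$. Then $K\psi$ has $(3\kappa+2,f')$-filters at scale $r$, with $f'$ rapid and depending only on $\kappa,f,g,D$.
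\item If $\psi\otimes\psi'$ has $(\kappa,f)$-filters at scale $r$, then so does $\psi$.
\item An $f$-invertible state has filters at all scales, with constants depending only on $f,D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $\Pi$ be the given filter at $x$, put $Z=B(x,3\kappa r)$, and define
\begin{equation}\label{eq:newfilter}
\Pi'=\tau_1^{\bar K^{Z,r}}(\Pi).
\end{equation}
Then $\|\tau_1^K(\Pi')-\Pi\|\leq|Z|g(r)$. For even $a\in\cA_{B(x,r)}$, the operator $\tau_1^K(a)$ is within $|B(x,r)|g(r)\|a\|$ of an even element of $\cA_{B(x,3r)}$ of the same norm. Applying $\tau_1^K$ therefore reduces both inequalities for $\Pi'$ to those for $\Pi$.

For (2), apply the conditional expectation $\mathrm{id}\otimes\psi'$ to the filters, and use the Schwarz inequality. For (3), the vacuum projection of $B(x,r)$ is an exact filter for $\Omega$, and we apply (1) and (2).
\end{proof}

\subsection{Removing small errors}
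\begin{proposition}\label{prop:clean}
Given $D,\kappa$ and a rapid $f$, there are $R_*$ and a rapid $h$ with the following property. Let $R\geq R_*$, and let $\psi$ have $(\kappa,f)$-filters at all scales $r\geq R$. Let $n_x\in\cA_{\{x\}}$ be $G$-invariant projections with $\|n_x\|_\psi\leq f(R)$. Then there is an $h$-generator $K$, with no terms of radius $\leq R$, such that
\[
(K\psi)(n_x)=0\qquad\text{for all }x.
\]
Moreover, $K_{x,r}$ is a translation-covariant function of finitely many of the filters and projections, whose supporting balls lie in $B(x,r)$. For fixed $R$ and $r$, it is uniformly Lipschitz in the filters.
\end{proposition}
\begin{proof}
Put $\kappa'=3\kappa+2$, and let $f'$ be given by Lemma~\ref{lem:filters}(1) for $g=g_0$.

\emph{One step.} Let $\phi$ be a state with cyclic vector $\xi$, and suppose that $\|n_x\xi\|\leq\eps\leq1$ for all $x$. Suppose $\phi$ has $(\kappa',f')$-filters $\Pi_x$ at a scale $r$ with $f'(r)\leq\eps^2$. Then $\|n_x\Pi_x\|\leq2\eps$. Put $\ell=\kappa'r$. If $|y-z|>\ell$, then $n_z$ commutes with $\Pi_y$, so
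\begin{equation}\label{eq:twopoint}
\|n_yn_z\xi\|\leq\|n_y\Pi_yn_z\xi\|+\eps^2\leq3\eps^2.
\end{equation}
Define elements of $\cA_{B(x,2\ell)}$ by
\[
a_x=n_x\Big(\sum_{z\in B(x,2\ell)}n_z\Big)^{-1},\qquad k_x=\Pi_xa_x-a_x\Pi_x,
\]
where $a_x=0$ on the kernel of $n_x$. Since $0\leq a_x\leq n_x$, we have $\|k_x\|\leq4\eps$ and
\[
\|(k_x+a_x)\xi\|\leq\|\Pi_xa_x\Pi_x\|+2\eps^2\leq6\eps^2,\qquad\|k_xn_y\xi\|\leq4\eps^2.
\]
Let $k$ be the time-independent generator with terms $k_x$. Taylor's formula gives
\begin{align*}
\|n_y\|_{k\phi}&\leq\|(n_y+[n_y,k])\xi\|+\tfrac12\|[[n_y,k],k]\|\\
&\leq\Big\|n_y\Big(1-\sum_{x\in B(y,2\ell)}a_x\Big)\xi\Big\|+C\ell^{2D}\eps^2.
\end{align*}
The operator in the last norm is a function of the commuting projections $n_z$, bounded by $(4\ell+1)^D$. Consider a joint eigenspace on which $n_y=1$, and $n_z=0$ whenever $\ell<|z-y|\leq4\ell$. If $B(y,\ell)$ contains $q$ sites with $n_x=1$, then $a_x=1/q$ at each of them, and the operator vanishes there. Its value on $\xi$ is therefore controlled by \eqref{eq:twopoint}. For large $r$, we obtain
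\begin{equation}\label{eq:newton}
\|n_y\|_{k\phi}\leq C'\ell^{2D}\eps^2\leq r^{3D}\eps^2.
\end{equation}

\emph{Iteration.} Choose a non-decreasing unbounded function $p$, and put $\eps(r)=r^{-p(r)}$. If $p$ grows slowly enough, then for large $r$ we have $p(r^{4/3})\leq p(r)+1$ and $\eps(r)^2\geq\max\{f(r),f'(r)\}$. Once $p(r)\geq7D$, we also have
\begin{equation}\label{eq:gain}
r^{3D}\eps(r)^2\leq\eps(r^{4/3}).
\end{equation}
Put $R_j=R^{(4/3)^j}$ for $j\geq0$. Step $j$ is the step above with $r=R_j$ and $\eps=\eps(R_j)$, run in the time interval $[1-2^{-j},1-2^{-j-1}]$. Its terms have radius $\rho_j=\lceil2\kappa'R_j\rceil$. After the change of time variable, their norms are at most $C2^j\eps(R_j)\leq R_j\eps(R_j)$.

We check inductively that step $j$ can be performed. If $R_*$ is large, the generator formed by the earlier steps has $\sigma\leq1$ and radius at most $R_j^{7/8}/2$. It is thus $g_0$-local at scale $R_j$, and \eqref{eq:newfilter}, applied to the original filters, supplies the filters needed. The bound on the $n_x$ follows from \eqref{eq:newton} and \eqref{eq:gain}.

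The bounds $R_j\eps(R_j)$ are dominated by a rapid function of $\rho_j$ that is independent of $R$. So the steps together form an $h$-generator $K$, and $(K\psi)(n_x)=0$ by continuity in time. The last assertions follow by induction from the formulas for $k_x$ and $\Pi'$.
\end{proof}

We usually take $n_x=\nu_x$ on a set $Y$ and $n_x=0$ elsewhere, and call this \emph{cleaning $Y$}. Suppose we have a uniformly invertible family, indexed by $R$, with $\|\nu_x\|_\psi=O(R^{-\infty})$ on $Y$. After enlarging $f$, the proposition applies for all large $R$. The cleaned states are uniformly invertible. By Lemma~\ref{lem:LR}, cleaning changes the expectation of $a\in\cA_Z$ by at most $|Z|\,\|a\|\,O(R^{-\infty})$.

\subsection{Local determination of phases}
The next lemma uses the swap trick of \cite{ANW}. It does not require finite fibres.

\begin{lemma}\label{lem:localize}
Let $\psi$ be $f$-invertible, with $\psi$ and its inverse both on the set $\Lambda$. Suppose $\psi=\psi|_Z\otimes\Omega$. Then $\psi|_Z$ is $f'$-invertible with an inverse on $Z^{+R}$, where $f'$ and $R$ depend only on $f,D$.
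\end{lemma}
\begin{proof}
Let $K$ disentangle $\psi\otimes\check\psi$, and put $\chi=K(\Omega\otimes\check\psi)$. By Lemma~\ref{lem:LR}, $\|\nu_x\|_\chi=O(R^{-\infty})$ outside $Z^{+R}$. Clean these sites to obtain $\chi'$.

The state $\psi\otimes\chi$ is disentangled in three steps. Apply $\bar K$ to $\chi$, exchange the first two factors of $\psi\otimes\Omega\otimes\check\psi$ over $Z$, and apply $K$ to the last two. This automorphism is generated by $\sum_{x\in Z}\tau_1^{\bar K}(S_x)$, with $S_x$ as in \eqref{eq:swap}. Expand each summand as a telescoping series of its local approximations. We get a generator whose terms are centred in $Z$, and whose control depends only on $f,D$.

Let $E$ consist of its terms of radius at most $R$. Then $E(\psi\otimes\chi')$ is the vacuum outside $Z^{+R}$, and every $\nu_x$ has expectation $O(R^{-\infty})$ in it. By Lemma~\ref{lem:filters}, its restriction to $Z^{+R}$ has filters with constants independent of $R$. For a sufficiently large $R$, Proposition~\ref{prop:clean} disentangles this restriction within $Z^{+R}$.
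\end{proof}

Two states are \emph{$\eps$-close on $Y$} if their systems agree on $Y$, and $|\psi(a)-\psi'(a)|\leq\eps\|a\|$ for every $a$ supported in a subset of $Y$ of diameter at most $1/\eps$.

\begin{proposition}\label{prop:rigid}
There is $\eps>0$, depending only on $f,D$, such that two $f$-invertible states $\psi,\psi'$ have the same class in $\IP_d^\Gamma$ in either of the following cases.
\begin{enumerate}
\item They are $\eps$-close everywhere.
\item The group $\Gamma$ lies in the hyperplane $x_1=0$, and they are $\eps$-close on a half-space $x_1\leq c$ or $x_1\geq c$.
\end{enumerate}
\end{proposition}
\begin{proof}
Adjoin ancillas wherever the systems differ, so that they agree. Let $K$ disentangle $\psi\otimes\check\psi$. The state $\chi=K(\psi'\otimes\check\psi)$ represents $[\psi']-[\psi]$, and is invertible with control depending only on $f$. If $4R\leq1/\eps$ and the states are $\eps$-close on $B(x,2R)$, then $\chi(\nu_x)\leq\eps+2g(R)$. For small $\eps$, we can therefore clean all such sites. This proves (1).

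In case (2), say on $x_1\leq c$, cleaning and Lemma~\ref{lem:localize} allow us to assume that $\chi$, its inverse and their disentangler live in a half-space $x_1\geq c'$. Let $\chi^\infty$ be the tensor product of the translates of $\chi$ by $j(e_1+e_{D+1})$, $j\geq0$. Its system has finite fibres. It is invertible, because the translates occupy different layers of the new virtual coordinate. Now $\chi^\infty$ is the tensor product of $\chi$ and a translate of $\chi^\infty$, and a translation does not change the phase. Hence $[\chi]=0$.
\end{proof}

\section{Restoring translation symmetry}\label{sec:restore}
From now on, $\Gamma=\Z e_1\oplus\Gamma'$, where $\Gamma'$ is a subgroup of $\{0\}\times\Z^{d-1}$. We write $T$ for translation by $e_1$.

\begin{theorem}\label{thm:restore}
Let $\psi$ be a $\Gamma$-invariant state on a $\Gamma$-invariant $d$-dimensional system. Suppose there are $\Gamma'$-invariant $f$-generators $K(s)$, Lipschitz in $s\in\R$ for $\|\cdot\|_\infty$, such that
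\[
K(s)\psi=\Omega,\qquad K(s+1)=TK(s).
\]
Then $[\psi]=0$ in $\IP_d^\Gamma$.
\end{theorem}

The proof occupies this section. We keep the letter $\psi$ after adjoining ancillas, and all disentanglers are disentanglers for $\psi$. The original set of sites is $\Lambda\subseteq\Z^D$.

\subsection{Interpolating between distant translates}
Neighbouring domains of size $L$ will use values of $s$ that differ by about $L$. We need to interpolate between these values at a speed independent of $L$.

\begin{lemma}\label{lem:cube}
For integers $m,M\geq1$, there is a $\Gamma$-invariant enlargement of the system by ancillas, on $\Lambda\times\{0,\dots,M\}^m$, with disentanglers
\[
Q(w;s),\qquad w=(w_1,\dots,w_m)\in[0,1]^m,\quad s=(s_0,\dots,s_m)\in\R^{m+1},
\]
that have the following properties.
\begin{enumerate}
\item They are $\Gamma'$-invariant, and adding $1$ to all the $s_c$ translates $Q$ by $T$.
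\item If $w_c=0$, then $Q$ is independent of $s_c$. If some $w_c=1$, then $Q$ is independent of $s_0$.
\item They are $f_1$-generators. If $\max_cs_c-\min_cs_c\leq M$, then
\[
\|Q(w;s)-Q(w';s')\|_\infty\leq C_1\big(|w-w'|+|s-s'|\big).
\]
Both $f_1$ and $C_1$ are independent of $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first transform a Lipschitz path $\gamma$ of disentanglers, parametrized by $[0,1]$ and with a common control, into a new path $\cS\gamma$. Place $M+1$ copies of the system at heights $0,\dots,M$ in a new virtual coordinate, with $\psi$ on the bottom layer. For $v\in[0,1]$, let $\mathcal C_v$ be the circuit that applies $e^{vS}$ to the vertical pairs of sites at heights $(0,1),(2,3),\dots$, and then to those at heights $(1,2),(3,4),\dots$. It preserves $\Omega$, and $\mathcal C_1$ permutes the layers in a single cycle. Number the layers $0,\dots,M$ along this cycle, starting with the bottom one.

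Put $\gamma_i=\gamma(i/M)$, and consider the five-letter word that acts as
\[
(\gamma_0,\bar\gamma_0,\gamma_0,\bar\gamma_0,\gamma_0)\ \text{ on layer }0,\qquad
(0,\bar\gamma_i,\gamma_0,\bar\gamma_0,\gamma_i)\ \text{ on layer }i\geq1.
\]
Increase the radii in the last two letters by $2$, to leave room for conjugation by $\mathcal C_v$. The path $\cS\gamma$ has four stages of equal length.
\begin{enumerate}[label=(\alph*)]
\item Multiply the last four letters by a factor rising from $0$ to $1$. These letters cancel throughout.
\item Conjugate the terms of the last two letters by $\mathcal C_v$, keeping their centres, as $v$ rises from $0$ to $1$. These two letters together preserve $\Omega$, and so do their conjugates. At the end, the last letter acts as $\gamma_M$ on layer $0$ and as $\gamma_{i-1}$ on layer $i\geq1$.
\item On each layer $i\geq1$, move the last letter along $\gamma$ from $\gamma_{i-1}$ to $\gamma_i$.
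\item Multiply everything except the last letter on layer $0$ by a factor falling from $1$ to $0$. The scaled letters cancel throughout.
\end{enumerate}
Thus $\cS\gamma$ is a path of disentanglers. Its starting point depends only on $\gamma(0)$, and its endpoint only on $\gamma(1)$. The formula for $\cS\gamma$ is linear in $\gamma$, is bounded for the supremum norm, and commutes with translations. The Lipschitz constant of $\cS\gamma$ is at most $C(1+\operatorname{Lip}(\gamma)/M)$. Indeed, in stage (b) a term moves at speed at most a constant times its norm times the size of its support, and this is bounded. In stage (c), each layer traverses a parameter interval of length $1/M$. All these constants, and the control of $\cS\gamma$, are independent of $M$.

Now put $Q_0(s_0)=K(s_0)$. Define $Q_c$ recursively as the value of $\cS\gamma$ at $w_c$, where
\[
\gamma(v)=Q_{c-1}\big(w_1,\dots,w_{c-1};\,(1-v)s_0+vs_c,\dots,(1-v)s_{c-1}+vs_c\big).
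\]
Take $Q=Q_m$. Property (1) is clear. Property (2) follows by induction, because $\gamma(0)$ does not involve $s_c$ and $\gamma(1)$ does not involve $s_0$. Property (3) also follows by induction, because the Lipschitz constant of this $\gamma$ is at most a constant times $M$.
\end{proof}

\subsection{Slowly varying disentanglers}
Fix $m=21^D$. For a site $x$ of the enlarged system, let $\ux\in\Lambda$ be the site below it. A \emph{field} is a map $F$ from $\Lambda$ to the disentanglers with control $f_1$. It is \emph{$\eta$-slow} if
\[
\|F(x)-F(y)\|_\infty\leq\eta\qquad\text{whenever }|x-y|\leq1/\eta.
\]
The group $\Gamma$ acts on fields by translating both arguments and values.

\begin{lemma}\label{lem:slow}
There are $\eta>0$ and a rapid $f_2$, independent of $M$, and a $\Gamma$-covariant rule assigning to each $\eta$-slow field $F$ a disentangler $W(F)$ with control $f_2$. The term $W(F)_{x,r}$ depends only on the restriction of $F$ to $B(\ux,r)$. For fixed $r$, this dependence is uniformly Lipschitz.
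\end{lemma}
\begin{proof}
Define an $f_1$-generator by $F^\sharp_{x,r}=F(\ux)_{x,r}$. Compare it near $x$ with the disentangler $F(\ux)$. For $R\leq1/\eta$, Lemmas~\ref{lem:LR} and~\ref{lem:relative} give
\[
\|\nu_x\|_{F^\sharp\psi}\leq2g(R)+2R(2R+1)^{D+m}\eta.
\]
This can be made arbitrarily small by choosing $R$ and then $\eta$. Since $K(0)$ disentangles $\psi$, we can fix covariant filters for $\psi$ with constants independent of $M$. Transport them to $F^\sharp\psi$ by \eqref{eq:newfilter}, and apply Proposition~\ref{prop:clean} with $R=R_*$. Let $W(F)$ be $F^\sharp$ followed by the resulting generator. Its dependence on $F$ is as claimed, by \eqref{eq:newfilter} and the last part of that proposition.
\end{proof}

Now fix an integer $L\geq\max\{2/\eta,8C_1/\eta^2\}$, and put $M=15L$. From here on, constants may depend on $L$.

If two $\eta$-slow fields differ at finitely many points, then $\|W(F)-W(F')\|_1<\infty$. Both generators disentangle the pure state $\psi$, so its cyclic vector is an eigenvector of $u(W(F),W(F'))$. Call the eigenvalue $\zeta(F,F')\in\U(1)$. Then
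\begin{equation}\label{eq:cocycle}
\zeta(F,F')\zeta(F',F'')=\zeta(F,F'').
\end{equation}
If $F$ and $F'$ differ at a single point, then Lemmas~\ref{lem:relative} and~\ref{lem:slow} give
\begin{equation}\label{eq:onepoint}
\zeta(F,F')\to1\quad\text{uniformly as }\ \sup_x\|F(x)-F'(x)\|_\infty\to0.
\end{equation}

\subsection{Markers and their Berry phases}
A \emph{marking} $\mu$ is a set of points of $\Lambda$, called markers, each with a colour in $\{1,\dots,m\}$. We require that distinct markers be more than $L$ apart, that every site be within $L$ of a marker, and that distinct markers of the same colour be more than $10L$ apart. Let $\mu_c$ be the set of markers of colour $c$.

We associate a field to $\mu$, together with a deformation that erases $\mu$ inside a growing bubble. Let $\cut(v)=\max\{0,\min\{1,v\}\}$. For a centre $y\in\R^D$ and a radius $b\geq0$, put
\[
\lambda(x)=y_1+\cut\Big(\frac{|x-y|}b-1\Big)(x_1-y_1),\qquad\chi(x)=\cut\Big(2+\frac{|x-y|-b}L\Big),
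\]
with $\lambda(x)=x_1$ when $b=0$. The function $\lambda$ is $3$-Lipschitz in $x$ and $4$-Lipschitz in $b$. Define $F_{\mu,y,b}(x)=Q(w;s)$, where
\[
w_c=\chi(x)\cut\Big(2-\frac{\dist(x,\mu_c)}L\Big),\qquad s_0=\lambda(x),\qquad s_c=\lambda(z_c).
\]
Here $z_c$ is the marker of colour $c$ within $2L$ of $x$ if there is one, and $z_c=x$ otherwise. For $b=0$, the field does not depend on $y$, and we call it $F_\mu$. The construction is $\Gamma$-covariant by Lemma~\ref{lem:cube}(1).

\emph{These fields are $\eta/2$-slow.} To see this, let $|x-x'|\leq2/\eta\leq L$. We claim that a single tuple $s$ can be used at both points. If $w_c$ is positive at both, they have the same $z_c$. If $w_c$ vanishes at one of them, then $s_c$ can be changed freely there. If $\chi(x)=1$, then some $w_c$ equals $1$ at $x$, so $s_0$ can be changed freely at $x$. If $\chi(x)<1$, then $\lambda(x)=\lambda(x')=y_1$. This proves the claim. The entries of the common tuple are values of $\lambda$ on a set of diameter at most $5L$, so they differ by at most $M$. The weights $w_c$ are $2/L$-Lipschitz. Hence Lemma~\ref{lem:cube}(3) bounds the difference of the two values of the field by $4C_1/(\eta L)\leq\eta/2$.

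\begin{lemma}\label{lem:lift}
There is a $\Gamma$-invariant real-valued function $\theta$, defined on pairs of markings that agree outside a finite set, with the following properties.
\begin{enumerate}
\item $e^{i\theta(\mu,\mu')}=\zeta(F_\mu,F_{\mu'})$, and $\theta(\mu,\mu')+\theta(\mu',\mu'')=\theta(\mu,\mu'')$.
\item Among pairs that agree outside $B(y,R)$, where $y\in\Lambda$ and $R\geq4L$, we have $|\theta(\mu,\mu')|\leq CR^{D+1}$. Their restrictions to $B(y,7R)$ determine $\theta(\mu,\mu')$ up to $O(R^{-\infty})$.
\end{enumerate}
\end{lemma}
\begin{proof}
A small change of $(y,b)$ changes $F_{\mu,y,b}$ slightly, and only at the $O((1+b)^D)$ sites near the bubble. Make these changes one site at a time. The intermediate fields are $\eta$-slow. By \eqref{eq:cocycle} and \eqref{eq:onepoint}, the function
\begin{equation}\label{eq:bubble}
\R^D\times[0,\infty)\to\U(1),\qquad(y,b)\mapsto\zeta(F_{\mu,y,b},F_{\mu',y,b}),
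\end{equation}
is therefore continuous. When $b-|y|$ is large, all weights vanish near the set where $\mu$ and $\mu'$ differ. The two fields then coincide, and \eqref{eq:bubble} equals $1$. So it has a unique continuous real argument that vanishes for large $b-|y|$. At $b=0$, this argument is continuous in $y$ and constant modulo $2\pi$, hence constant. Call its value $\theta(\mu,\mu')$. Invariance and additivity follow from uniqueness.

For (2), centre the bubble at the given point $y$. The two fields agree outside $B(y,2R)$ for all $b$, and coincide for $b\geq2R$. Divide $[0,2R]$ into $O(R)$ intervals of a small fixed length. On each interval, \eqref{eq:bubble} varies by a product of $O(R^D)$ continuous factors, each starting at $1$ and staying within distance $1$ of it by \eqref{eq:onepoint}. This gives the bound on $\theta$.

Next, apply Lemma~\ref{lem:relative}, with $Z$ the set of sites over $B(y,4R)$ and $\delta=O(R^{-\infty})$. The truncated generators depend only on the fields in $B(y,6R)$, hence only on the markings in $B(y,7R)$. These restrictions thus determine \eqref{eq:bubble} up to $O(R^{-\infty})$, uniformly in $b$. For large $R$, the same is then true of its continuous argument, which vanishes at $b=2R$.
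\end{proof}

If $G$ has an antiunitary element, then $\zeta$ is real, being the expectation of an invariant operator in an invariant state. In that case \eqref{eq:bubble} is constant and $\theta=0$.

\subsection{Random markings}
Let $\omega=(\omega_{z,j})$ be independent fair bits, indexed by $z\in\Lambda$ and $j\geq1$. We build a marking in rounds. A site $z$ is a \emph{candidate} in round $j$ if it is the only site of $B(z,10L)$ whose $j$-th bit is $1$. A candidate becomes a marker unless an earlier marker lies within distance $L$. It receives the least colour not yet used within distance $10L$. Such a colour exists, because a ball of radius $10L$ holds at most $m$ points that are pairwise more than $L$ apart.

Call a site \emph{settled} once it has been a candidate. Its status never changes afterwards, and it is within $L$ of a marker. A site is still unsettled after $R$ rounds with probability at most $e^{-cR}$, for a constant $c>0$. We thus obtain a marking $\mu(\omega)$ almost surely, covariantly in $\omega$. The status of $z$ after $R$ rounds depends only on the first $R$ bits at the sites of $B(z,10LR)$. We abbreviate
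\[
W(\omega)=W(F_{\mu(\omega)}),\qquad\theta(\omega,\omega')=\theta(\mu(\omega),\mu(\omega')).
\]

For a finite set $Y\subseteq\Lambda$, let $\omega^Y$ be obtained by resampling all bits at the sites of $Y$, and write $\omega^y=\omega^{\{y\}}$. If $|z-y|>10Lj$, then $\mu(\omega)$ and $\mu(\omega^y)$ can differ at $z$ only if $z$ is unsettled after $j$ rounds. The radius about $y$ of the set where they differ therefore has an exponential tail. By Lemma~\ref{lem:lift}(2), the moments of $\theta(\omega,\omega^y)$ are bounded uniformly in $y$.

Let $\Delta_Y(\omega)$ be the average of $\theta(\omega^Y,\omega)$ over the resampled bits, and write $\Delta_y=\Delta_{\{y\}}$. This averaging is the reason we need $\theta$ to be real-valued. Additivity gives
\begin{equation}\label{eq:potential}
\theta(\omega,\omega^y)=\Delta_Y(\omega^y)-\Delta_Y(\omega),\qquad y\in Y.
\end{equation}
Hence $\Delta_y=(1-\E_y)\Delta_Y$, where $\E_y$ averages over the bits at $y$.

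Expand in the orthonormal basis of Walsh functions $\mathrm w_X=\prod_{(z,j)\in X}(-1)^{\omega_{z,j}}$, where $X$ is a finite set of bits. The coefficient of $\mathrm w_X$ in $\Delta_y$ vanishes unless $X$ contains a bit at $y$. If it does, the coefficient agrees with that in $\Delta_Y$ for every $Y\ni y$. It is therefore a number $\widehat H(X)$ independent of the choice of $y$, and $\widehat H$ is $\Gamma$-invariant. Define the classical finite-range Hamiltonian
\[
H^R=\sum_X\widehat H(X)\,\mathrm w_X,
\]
where $X$ runs over the non-empty sets of bits from the first $R$ rounds whose sites have diameter at most $R$.

\begin{lemma}\label{lem:H}
The difference $H^R(\omega^y)-H^R(\omega)$, which is a finite sum, is within $O(R^{-\infty})$ of $\theta(\omega,\omega^y)$ in $L^2$.
\end{lemma}
\begin{proof}
Outside an event of probability $O(R^{-\infty})$, the two markings agree outside $B(y,R)$, and all sites of $B(y,7R)$ are settled after $R$ rounds for both samples. By Lemma~\ref{lem:lift}(2), $\theta$ is then within $O(R^{-\infty})$ of a function of the first $R$ bits of both samples in $B(y,(7+10L)R)$. That function is bounded by $CR^{D+1}$. The exceptional event is controlled by the fourth moment of $\theta$.

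Averaging and rescaling $R$, we find that $\Delta_y$ is within $O(R^{-\infty})$ in $L^2$ of a function of the first $R$ bits in $B(y,R/2)$. The Walsh terms of $\Delta_y$ omitted from $H^R$ are orthogonal to all such functions, so their sum has norm $O(R^{-\infty})$. Now use \eqref{eq:potential}.
\end{proof}

\subsection{Superposing the markings}
\begin{proof}[Proof of Theorem~\ref{thm:restore}]
Let $R$ be a large integer. Put $W^R(\omega)_{x,r}=W(\omega)_{x,r}$ if $r\leq R$ and all sites of $B(\ux,2R)$ are settled after $R$ rounds. Put $W^R(\omega)_{x,r}=0$ otherwise. This is an $f_2$-generator, and its terms at $x$ depend only on the first $R$ bits in $B(\ux,(10L+2)R)$.

At each $y\in\Lambda$, adjoin the even ancilla $L^2(\{0,1\}^R)$, with the constant function $1$ as vacuum. The group $G$ acts on it trivially or by complex conjugation. Reading the bits as multiplication operators turns $\sum_rW^R(\omega)_{x,r}$ into a term of bounded norm and radius $O(R)$. These terms form a $\Gamma$-invariant generator $\mathbf W^R$.

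Also, $-iH^R$ is a $\Gamma$-invariant generator of radius $R$, once we centre each $X$ at its lexicographically least site. Its terms are bounded uniformly in position, since $|\widehat H(X)|\leq\sup_y\|\Delta_y\|_2$. It is $G$-invariant, because it vanishes if $G$ has an antiunitary element. Put
\[
\Phi_R=(\mathbf W^R,-iH^R)\psi.
\]
This state has the same $\Gamma$-invariant phase as $\psi$. We check that it can be cleaned.

Consider first $\nu_x$ for the site spaces present before the bits were adjoined. Its expectation in $\Phi_R$ is $\E\,(W^R(\omega)\psi)(\nu_x)$. If all sites of $B(\ux,3R)$ are settled after $R$ rounds, then $W^R(\omega)^{\{x\},R}=W(\omega)^{\{x\},R}$. Since $W(\omega)$ is a disentangler, this expectation is $O(R^{-\infty})$.

Next, the vacuum projection of the new ancilla at $y$ is $\E_y$. Computing with finitely many terms and passing to the limit gives
\begin{equation}\label{eq:overlap}
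\Phi_R(\E_y)=\E\Big[e^{-i(H^R(\omega^y)-H^R(\omega))}\,\psi\big(u(W^R(\omega),W^R(\omega^y))\big)\Big].
\end{equation}
Let $Z$ be the set of sites over $B(y,(10L+3)R)$. All terms of $W^R(\omega)-W^R(\omega^y)$ have radius at most $R$ and lie in $Z$. Outside an event of probability $O(R^{-\infty})$, the two markings agree outside $B(y,R)$, and $B(y,(10L+6)R)$ is settled after $R$ rounds for both samples. In that case, Lemma~\ref{lem:relative} applies to the pair $W(\omega),W(\omega^y)$ with $\delta=O(R^{-\infty})$. Moreover, $W$ and $W^R$ have the same truncation to $(Z,R)$ for both samples. The second factor in \eqref{eq:overlap} is then $e^{i\theta(\omega,\omega^y)}+O(R^{-\infty})$. By Lemma~\ref{lem:H}, $\Phi_R(\E_y)=1-O(R^{-\infty})$. Altogether,
\begin{equation}\label{eq:small}
\|\nu_x\|_{\Phi_R}=O(R^{-\infty})\qquad\text{at every site of the full system}.
\end{equation}

It remains to find filters. The generator $\mathbf W^R$ has $\rho=O(R)$ and $\sigma=O(R^{2(D+m)})$. For large $R$, it is thus $g_0$-local at all scales $r\geq R'\coloneqq R^{4(D+m)}$. So is $-iH^R$, since its terms commute and have radius $R$. Applying Lemma~\ref{lem:filters}(1) twice, we obtain filters for $\Phi_R$ at all scales $r\geq R'$, with constants independent of $R$. The bound \eqref{eq:small} is also $O(R'^{-\infty})$. For large $R$, Proposition~\ref{prop:clean} therefore gives a $\Gamma$-invariant disentangler for $\Phi_R$.
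\end{proof}

\section{Weak and strong interacting phases}\label{sec:weak}

\subsection{Stacking and coarse-graining}
There are homomorphisms
\[
\IP_{d-1}^{\Gamma'}\xrightarrow{\ \st\ }\IP_d^\Gamma\xrightarrow{\ \iota\ }\IP_d^{\Gamma'}.
\]
The stacking map $\st$ places a copy of a state on every hyperplane $x_1=n$, and $\iota$ forgets invariance under $T$. Let $\beta_N$ be the \emph{coarse-graining} endomorphism of $\IP_d^\Gamma$, given by pushing forward along $x_1\mapsto\lfloor x_1/N\rfloor$.

\begin{lemma}\label{lem:beta}
We have $\iota\circ\st=0$, $\ \beta_N\circ\st=N\st$ and $\iota\circ\beta_N=\iota$.
\end{lemma}
\begin{proof}
A stack occupying only $x_1<0$ agrees with the full stack on one half-space, and with the vacuum on the other. Likewise, a state coarse-grained only on $x_1\geq0$ agrees with the original state on one half-space, and with the fully coarse-grained state on the other. Proposition~\ref{prop:rigid}(2) gives the first and third identities. The second holds by definition.
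\end{proof}

The next two lemmas are the counterpart, in our setting, of the split injectivity in \cite{Kubota}. For quantum cellular automata, periodic representatives are obtained by a torus trick; see \cite{Hastings,KLH}.

\begin{lemma}\label{lem:inj}
The map $\st$ is injective.
\end{lemma}
\begin{proof}
Suppose that a $\Gamma$-invariant $K$ disentangles the stack of $\phi$, with any ancillas absorbed into $\phi$. Its terms of radius less than $N/4$ descend to a generator $K_N$ on the cylinder where $x_1\in\Z/N$. Lemma~\ref{lem:LR} holds there with the same constants. So every $\nu_x$ has expectation $O(N^{-\infty})$ in $K_N\phi^{\otimes N}$.

Fold the cylinder by $x_1\mapsto\dist(x_1,N\Z)$, and regard this coordinate as virtual. We obtain a uniformly invertible family of $(d-1)$-dimensional states representing $N[\phi]$. Cleaning shows that $N[\phi]=0$ for all large $N$. Hence $[\phi]=0$.
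\end{proof}

\begin{lemma}\label{lem:surj}
The map $\iota$ is surjective.
\end{lemma}
\begin{proof}
Let $\psi$ represent a class in $\IP_d^{\Gamma'}$. Put $v=e_1+e_{D+1}$, and let $\psi_j,\check\psi_j$ be the translates of $\psi,\check\psi$ by $jv$. After adjoining ancillas, the state
\[
\Xi=\bigotimes_{j\in\Z}\psi_j\otimes\check\psi_j
\]
has two disentanglers that are invariant under $v$ and $\Gamma'$. The first is $\sum_jK_j^+$, where $K_j^+$ disentangles $\psi_j\otimes\check\psi_j$. The second is $\sum_jK_j^-$, where $K_j^-$ moves $\psi_{j-1}$ by $v$ into ancillas and then disentangles it together with $\check\psi_j$.

For a $1$-Lipschitz function $h\colon\Z\to\Z$, form a generator $K_h$ as follows. Keep a term of $K_j^+$ with centre $x$ if $j>h(x_1)$, and keep a term of $K_j^-$ if $j\leq h(x_1)$. Let $\Phi_h$ be the state $K_h\Xi$, with the last coordinate replaced by $k=x_{D+1}-h(x_1)$. By Lemma~\ref{lem:LR}, $\|\nu_x\|_{\Phi_h}=O(|k|^{-\infty})$. We use
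\[
h_0(n)=0,\qquad h_1(n)=\max\{n,0\},\qquad h_2(n)=n.
\]
Then $\Phi_{h_0}=\psi\otimes\Omega$, while $\Phi_{h_2}$ is $\Gamma$-invariant and has a $\Gamma$-invariant disentangler. The state $\Phi_{h_1}$ becomes arbitrarily close to $\Phi_{h_0}$ as $x_1\to-\infty$, and to $\Phi_{h_2}$ as $x_1\to+\infty$.

These systems do not yet have finite fibres. Clean the region $|k|>N$ in $\Phi_{h_1}$ and $\Phi_{h_2}$, and restrict all three states to $|k|\leq N$. By Lemma~\ref{lem:localize}, we get $d$-dimensional states $\chi_0,\chi_1,\chi_2$ with $d$-dimensional inverses, uniformly in $N$. The state $\chi_2$ defines a class in $\IP_d^\Gamma$. For large $N$, Proposition~\ref{prop:rigid}(2) gives $[\psi]=[\chi_0]=[\chi_1]=\iota[\chi_2]$.
\end{proof}

\subsection{Symmetry breaking and transfer}
Put $\Gamma_N=N\Z e_1\oplus\Gamma'$, and let $\res_N\colon\IP_d^\Gamma\to\IP_d^{\Gamma_N}$ be the symmetry breaking map. Let $\st_N\colon\IP_{d-1}^{\Gamma'}\to\IP_d^{\Gamma_N}$ stack on the hyperplanes $x_1\in N\Z$.

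\begin{lemma}\label{lem:cut}
If $\iota[\psi]=0$, then $\res_N[\psi]$ lies in the image of $\st_N$ for all large $N$.
\end{lemma}
\begin{proof}
Let $K$ be a $\Gamma'$-invariant disentangler for $\psi$, with ancillas. Keep only its ancillas in the slab $0\leq x_1<N$, and its terms with $[x_1-r,x_1+r]\subseteq[0,N)$. Repeat these with period $N$, and apply the resulting generator to $\psi$. This gives a uniformly invertible family $\Psi_N$ representing $\res_N[\psi]$.

We also form a state with a single wall. Use the ancillas and terms of $K$ contained in $x_1\geq0$, and those of $T^{-N}K$ contained in $x_1<0$. Applying this generator to $\psi$ gives a state $\Phi_N$. Both $K$ and $T^{-N}K$ disentangle $\psi$, so $\|\nu_x\|_{\Phi_N}=O(|x_1|^{-\infty})$ uniformly in $N$. Clean the region $|x_1|>N/4$, and let $\phi_N$ be the restriction of the result to $-N/2\leq x_1<N/2$. For large $N$, Lemma~\ref{lem:localize} shows that $\phi_N$ is invertible within this slab, uniformly in $N$. Collapsing the slab, we see that $\bigotimes_nT^{nN}\phi_N$ represents a class in the image of $\st_N$.

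The generators defining $\Psi_N$ and $\Phi_N$ have the same terms of radius at most $N/8$ centred in $|x_1|\leq3N/4$. By locality and periodicity, $\Psi_N$ and $\bigotimes_nT^{nN}\phi_N$ are thus $\eps$-close everywhere, for any fixed $\eps$ and large $N$. Apply Proposition~\ref{prop:rigid}(1).
\end{proof}

To return to the original unit cell, define the \emph{transfer}
\[
\tr_N\colon\IP_d^{\Gamma_N}\to\IP_d^\Gamma,\qquad[\chi]\mapsto\Big[\bigotimes_{j\in\Z/N}T^j\chi\Big].
\]
Here the factors $\cH_{x-je_1}$ at $x$ are ordered by the residue of $x_1-j$. This makes the system and the state $T$-invariant. The same prescription applies to generators, so $\tr_N$ is a well-defined homomorphism. Clearly $\tr_N\circ\st_N=\st$.

\begin{proposition}\label{prop:transfer}
For odd $N$, we have $\tr_N\circ\res_N=N$.
\end{proposition}
\begin{proof}
Let $\psi$ represent a class in $\IP_d^\Gamma$, and put $\Psi=\psi^{\otimes N}\otimes\check\psi^{\otimes N}$. Let the symmetric group on $N$ letters permute the copies of $\psi$, and let $P$ be the standard $N$-cycle. Write $P^{x_1}$ for the on-site transformation that acts at $x$ by the indicated power of $P$. The ordering in the definition of $\tr_N$ shows that
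\[
\psi'=(P^{x_1}\Psi)\otimes\Psi
\]
represents $\tr_N\res_N[\psi]-N[\psi]$. We verify the hypothesis of Theorem~\ref{thm:restore} for $\psi'$.

Let $\mathcal F$ be the finite group generated by these permutations on the first copy of $\Psi$ and the flip of the two copies. Adjoin $\C^2$ at each site, as in \eqref{eq:swap}. Representing $i$ by $J$, we obtain a real-linear $*$-representation of $\C[\mathcal F]$ on each site by $G$-invariant operators. Skew-adjoint elements of $\C[\mathcal F]$ thus give on-site generators, with norms bounded independently of the site. The operator $S$ is one of them.

As $N$ is odd, $P=aba^{-1}b^{-1}$, where $a=P^{(N+1)/2}$ and $b$ reverses the cycle. Choose skew-adjoint logarithms $X,Y\in\C[\mathcal F]$ of $a,b$. Being a commutator, $P$ has determinant $1$ in every irreducible representation. So each power of $P$ has a skew-adjoint logarithm that is traceless in every irreducible representation. Let $A$ be the on-site generator given at $x$ by such a logarithm of $P^{-x_1}$, depending only on $x_1$ modulo $N$.

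We now adapt the Whitehead lemma. Let $E$ apply one $\Gamma$-invariant disentangler to each copy of $\Psi$. Define a Lipschitz path $\Sigma_u$, $u\in[0,1]$, by concatenating the three paths of words
\[
(vE,0,v\bar E),\qquad(E,vS,\bar E),\qquad\big((1-v)E,S,(1-v)\bar E\big),\qquad0\leq v\leq1.
\]
All these words preserve $\Psi\otimes\Psi$. The first generates the identity, and the third generates the flip. For the second, we use that $S$ annihilates the vacuum. Consequently, the $\Gamma$-invariant words
\[
V_u=(\Sigma_u,\bar Y,\bar\Sigma_u,\bar X,\Sigma_u,Y,\bar\Sigma_u,X)
\]
preserve $\Psi\otimes\Psi$, and $((A,V_u),E)$ disentangles $\psi'$ for every $u$.

The words $V_0$ and $V_1$ are on-site. The propagator of $V_0$ is $aba^{-1}b^{-1}=P$. The propagator of $V_1$ is $1$, because the flip moves $b$ to the second copy, where it commutes with $a$. At the site $x$, the words $(A,V_0)$ and $(TA,V_1)$ therefore define smooth paths in the unitary group of $\C[\mathcal F]$ with the same endpoint $P^{1-x_1}$.

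This group is a product of unitary groups, so its fundamental group is detected by determinants. For both words, the time integral of the trace vanishes in each irreducible representation, since the letters of $V_0$ and $V_1$ occur in opposite pairs. The two paths are thus smoothly homotopic with fixed endpoints. Choose one homotopy for each residue of $x_1$ modulo $N$. This gives a Lipschitz path of on-site generators from $(A,V_0)$ to $(TA,V_1)$, all with the same propagator.

We have joined $K(0)=((A,V_1),E)$ to $((A,V_0),E)$, and then to $((TA,V_1),E)=TK(0)$, through $\Gamma'$-invariant disentanglers of $\psi'$. Extend this path to $\R$ by translation. Theorem~\ref{thm:restore} gives $[\psi']=0$.
\end{proof}

\subsection{The decomposition theorem}
\begin{theorem}\label{thm:exact}
Under the Basic Setup, for every $d\geq1$ and every subgroup $\Gamma'\subseteq\Z^{d-1}$, the sequence
\[
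0\longrightarrow\IP_{d-1}^{\Gamma'}\xrightarrow{\ \st\ }\IP_d^{\Z\oplus\Gamma'}\xrightarrow{\ \iota\ }\IP_d^{\Gamma'}\longrightarrow0
\]
is exact. The subgroup $\ker(\beta_2-1)$ is a complement to the image of $\st$, and every $\beta_N$ is the identity on it.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:beta}, \ref{lem:inj} and~\ref{lem:surj}, exactness reduces to $\ker\iota\subseteq\operatorname{im}\st$. Let $\iota[\psi]=0$. By Lemma~\ref{lem:cut} and Proposition~\ref{prop:transfer}, the class $N[\psi]=\tr_N\res_N[\psi]$ lies in the image of $\st$ for all large odd $N$. Since $N$ and $N+2$ are coprime, so does $[\psi]$.

Lemma~\ref{lem:beta} now shows that $\beta_2-1$ takes values in $\operatorname{im}\st$ and is the identity there. Its kernel is therefore a complement, and $\iota$ is injective on this kernel. Each $\beta_N$ commutes with $\beta_2$, so it preserves the kernel. It is the identity there because $\iota\beta_N=\iota$.
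\end{proof}

\begin{theorem}\label{thm:main}
Under the Basic Setup, for every $d\geq0$, there is an isomorphism, determined by the standard basis of $\Z^d$,
\[
\IP_d^{\Z^d}\simeq\bigoplus_{I\subseteq\{1,\dots,d\}}\IP_{d-|I|},
\]
with the following properties.
\begin{enumerate}
\item Coarse-graining by $N$ in direction $i$ multiplies the $I$-th summand by $N$ if $i\in I$, and fixes it otherwise.
\item The forgetful map $\IP_d^{\Z^d}\to\IP_d$ is the projection onto the summand $I=\emptyset$. Its kernel is generated by stacks of translation-invariant phases in the $d$ coordinate directions.
\end{enumerate}
\end{theorem}
\begin{proof}
More generally, for $J\subseteq\{1,\dots,d\}$, we decompose $\IP_d^{\Z^J}$ into summands indexed by $I\subseteq J$, by induction on $|J|$. Apply Theorem~\ref{thm:exact} in a direction $j\in J$. The stacks supply the summands with $j\in I$, and their complement supplies the others. Coarse-graining in another direction commutes with $\st$, $\iota$ and $\beta_2$, so it respects this splitting. This proves (1) and the description of the forgetful map. If $i\in I$, then by (1) the $I$-th summand lies in the image of $\beta_2-1$ for direction $i$. That image consists of stacks.
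\end{proof}

In particular, every invertible phase contains a translation-invariant state. Two translation-invariant invertible states in the same coarse phase are related by a translation-invariant evolution after suitable stacks are added.

\subsection{The strong-to-coarse comparison map}
Let $\mathfrak S$ be the poset of finite-index subgroups of $\Z^d$, and put $\IP_d^{\mathfrak S}=\colim_{\Gamma\in\mathfrak S}\IP_d^\Gamma$. Following \cite{LT}, call a class in $\IP_d^\Gamma$ or $\IP_d^{\mathfrak S}$ \emph{weak} if it maps into the maximal divisible subgroup of $\IP_d^{\mathfrak S}$. The \emph{strong quotient} is the quotient by the weak classes. As in \cite{LT}, the forgetful map to $\IP_d$ descends to the strong quotient provided that $\IP_d$ is reduced, that is, has no non-zero divisible subgroup.

\begin{corollary}
There is an isomorphism
\[
\IP_d^{\mathfrak S}\simeq\IP_d\oplus\bigoplus_{k<d}\big(\IP_k\otimes\Q\big)^{\oplus\binom dk},
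\]
under which the forgetful map is the projection onto $\IP_d$. If $\IP_d$ is reduced, the strong-to-coarse comparison map is an isomorphism, for the colimit and for every $\Gamma\in\mathfrak S$. The weak classes in $\IP_d^{\Z^d}$ are then exactly the sums of stacks.
\end{corollary}
\begin{proof}
The subgroups $N\Z^d$ are cofinal. Pushing forward along $x\mapsto\lfloor x/N\rfloor$ identifies $\IP_d^{N\Z^d}$ with $\IP_d^{\Z^d}$. The inverse is induced by $x\mapsto Nx$, since the composites move sites a bounded distance. By Theorem~\ref{thm:main}(1), breaking $N\Z^d$ to $nN\Z^d$ then multiplies the $I$-th summand by $n^{|I|}$. For $I\neq\emptyset$, the colimit of these maps is $\IP_{d-|I|}\otimes\Q$. If $\IP_d$ is reduced, these rational summands form the maximal divisible subgroup, so the weak classes are the kernel of the forgetful map. The remaining claims follow from Theorem~\ref{thm:main}(2).
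\end{proof}

\begin{example}
Consider spin systems with a finite unitary symmetry group $G$. Then $\IP_0\simeq H^1(G,\U(1))$, by the charge of the state vector. By Theorem~\ref{thm:exact}, $\IP_1$ is the quotient of $\IP_1^\Z$ by product states, so it can be studied without virtual coordinates. The $H^2(G,\U(1))$-valued index of an invertible spin chain is additive, vanishes exactly on the trivial phase, and takes every value on translation-invariant entangled pair states \cite{KSY}. Hence $\IP_1\simeq H^2(G,\U(1))$, and
\[
\IP_2^{\Z^2}\simeq\IP_2\oplus H^2(G,\U(1))^{\oplus2}\oplus H^1(G,\U(1)).
\]
The last three summands are the groups in which the weak indices of \cite{Jappens} take values. For trivial $G$, they vanish, and translation symmetry has no effect on the classification in two dimensions.
\end{example}

\section{Conclusion and outlook}
The classification of translation-invariant invertible phases reduces completely to that of coarse phases. Interactions may change the groups $\IP_k$, but they do not change how these groups are assembled, or how the unit cell acts on them. For instance, a sum of stacks that has order two becomes trivial when the unit cell is doubled in every direction, just as for band insulators.

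Two questions remain outside our results. The first is whether $\IP_d$ is always reduced. This is needed only to define the strong-to-coarse comparison map, and would follow from the finite generation predicted for compact Lie groups in \cite{FH}. The second concerns crystallographic groups with a non-trivial point group. Independent bits break point group symmetries as well, so the method of Section~\ref{sec:restore} may apply there. It would require higher-dimensional coherent families of disentanglers in place of the single path $K(s)$, and we have not constructed these.

\appendix
\section{Lieb--Robinson estimates}\label{app:LR}

\begin{proof}[Proof of Lemma~\ref{lem:LR}]
We use the usual commutator expansion \cite{HK,NSY}, which also holds for even fermionic operators \cite{NSYf}. Let $K'$ consist of some of the terms of $K$. Duhamel's formula bounds $\|\tau_t^K(a)-\tau_t^{K'}(a)\|$ by the integrated commutators of the evolved observable with the omitted terms. Iterating the Lieb--Robinson recursion for these commutators gives
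\begin{equation}\label{eq:chains}
\|\tau_t^K(a)-\tau_t^{K'}(a)\|\leq\|a\|\sum_{n\geq1}\frac{2^n}{n!}\sum\prod_{i=1}^n\|K_{x_i,r_i}\|.
\end{equation}
The inner sum runs over chains of balls $B(x_i,r_i)$ in which the first meets $Z$, consecutive ones meet, and the last belongs to an omitted term. For $K'=K^{Z,R}$, every such chain satisfies $\sum_i2r_i>R$.

For (1), this implies $\prod_i(2r_i+1)^p\geq R^p$. So \eqref{eq:chains} is at most
\[
|Z|\,\|a\|\,R^{-p}\exp\Big(2\sum_r(2r+1)^{2D+p}f(r)\Big)
\]
for every $p$. This also proves convergence of the limit defining $\tau^K$.

For (2), only chains with $n>R/(2\rho)\geq(1+\sigma)R^{1/8}/2$ occur, and the inner sum is at most $|Z|\sigma^n$. Since $n!\geq(n/e)^n$, the bound is at most $|Z|\,\|a\|\sum_{n>R^{1/8}/2}(4eR^{-1/8})^n$. For small $R$, we use the trivial bound $2\|a\|$ instead.
\end{proof}

Only the volume bound $|B(x,r)|\leq(2r+1)^D$ was used, so the same estimates hold on cylinders.

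\begin{proof}[Proof of Lemma~\ref{lem:relative}]
For finitely many terms, $u_t=U_t^*U_t'$ solves
\[
\dot u_t=\tau_t^K\big(K'(t)-K(t)\big)\,u_t,\qquad u_0=1.
\]
Two unitary solutions of equations of this form differ by at most the integral of the norm of the difference of their coefficients. The coefficients converge as more terms are included, so $u_t$ converges. The three displayed relations pass to the limit. In the last assertion, the terms of $K'-K$ inside $Z$ have total norm at most $2|Z|\sum_rf(r)$. By Lemma~\ref{lem:LR}(1), truncation therefore changes the coefficient by at most $2\delta+2|Z|^2g(R)\sum_rf(r)$.
\end{proof}

\end{document}
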